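\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathsf d}
\newcommand{\Ups}{\Upsilon}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator*{\esssup}{ess\,sup}

\title{Sharp logarithmic resolvent estimates for damped waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

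\begin{document}
\maketitle

\begin{abstract}
On a compact manifold, L\'eautaud proved that the resolvent of the damped wave operator grows at least logarithmically on the imaginary axis when the Geometric Control Condition fails. We obtain the optimal form of this estimate. The best constant is $2/(\pi\Ups)$, where $\Ups$ is the infimum of the top Lyapunov exponents of the invariant measures on the undamped set, and the estimate holds in frequency windows of bounded or shrinking length. On Anosov surfaces we prove that the resolvent norm is asymptotic to $\frac{2}{\pi\Ups}\log|s|$. The same is true on hyperbolic manifolds if the damping meets every horocycle, and we show by an example that this condition cannot be removed.
\end{abstract}

\noindent\textbf{Keywords:} damped waves, resolvent estimates, Lyapunov exponents, Ehrenfest time, fractal uncertainty principle.

\tableofcontents

\section{Introduction and main results}

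\subsection{Lower resolvent estimates for damped waves}

Let $M$ be a smooth compact connected Riemannian manifold of dimension $n\ge2$, without boundary. Let $m\geq0$ and $b\in L^\infty(M;\R_+)$. The damped wave equation and its generator are
\[
\partial_t^2u-\Delta u+mu+b\,\partial_tu=0,\qquad
\A=\begin{pmatrix}0&1\\ \Delta-m&-b\end{pmatrix}.
\]
The operator $\A$ acts on $H^1\times L^2$ with the squared norm $\|\nabla u_0\|^2+m\|u_0\|^2+\|u_1\|^2$, where $u_0$ is taken modulo constants if $m=0$. Decay rates for the energy are governed \cite{BD08} by the even function $R$ below, which we also measure in windows:
\[
R(s)=\|(is-\A)^{-1}\|\in(0,+\infty],\qquad R_L(\lambda)=\sup_{|s-\lambda|\le L}R(s).
\]

Write $\varphi^t$ for the geodesic flow and $\pr:S^*M\to M$ for the projection. If $b$ is continuous, the \emph{undamped set} $S\subset S^*M$ is the union of the orbits above which $b$ vanishes. The Geometric Control Condition (GCC) states that $S=\emptyset$, and it implies that $R$ is bounded \cite{RT}. Suppose instead that $S\neq\emptyset$, and that
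\begin{equation}\label{e:mod}
b\text{ has a nondecreasing modulus of continuity $\omega$ with }\omega(r)\log r\to0\text{ as }r\to0 .
\end{equation}
L\'eautaud \cite[Theorems 1.1 and 5.1]{Le} proved that, if $a>0$, $\varrho\ge0$ and $a\Ups_{\max}+\varrho<1/2$, then
\begin{equation}\label{e:Le}
R_{\lambda^{1-\varrho}}(\lambda)\ge\big(a/\sqrt2-o(1)\big)\log\lambda ,
\end{equation}
where $\Ups_{\max}$ is the maximal expansion rate of the flow on all of $S^*M$. The constant in \eqref{e:Le} is thus below $1/(2\sqrt2\,\Ups_{\max})$, and the windows are longer than $\lambda^{1/2}$.

To state the sharp estimate, let $K\subset S^*M$ be a nonempty compact invariant set. For invariant probability measures $\mu$, we put
\[
\Ups(\mu)=\lim_{t\to+\infty}\frac1t\int\log\|d\varphi^t\|\,d\mu,\qquad
\Ups(K)=\inf_{\supp\mu\subset K}\Ups(\mu)\le\Ups_{\max}.
\]
The infimum may be restricted to ergodic measures. Let $\ell(K)\in(0,+\infty]$ be the infimum of the periods of the closed orbits in $K$, and let
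\[
\omega_K(r)=\esssup\{b(x):\dist(x,\pr K)<r\}.
\]

\begin{theorem}\label{t:lower}
Let $b\in L^\infty(M;\R_+)$ and assume that $\omega_K(r)\log r\to0$ as $r\to0$.
\begin{enumerate}
\item If $\Ups(K)>0$, then for every function $L(\lambda)$ such that $L(\lambda)\log\lambda\to+\infty$,
\[
\liminf_{\lambda\to+\infty}\frac{R_{L(\lambda)}(\lambda)}{\log\lambda}\ge\frac{2}{\pi\Ups(K)} .
\]
Moreover, without any window, $\displaystyle\liminf_{s\to\pm\infty}\frac{R(s)}{\log|s|}\ge\frac1{\pi\Ups(K)}$.
\item If $\Ups(K)=0$, then $R_L(\lambda)/\log\lambda\to+\infty$ for every fixed $L>\pi/\ell(K)$.
\end{enumerate}
\end{theorem}

Under \eqref{e:mod} one may take $K=S$, so Theorem~\ref{t:lower} contains \eqref{e:Le}. No regularity of $b$ is required, only a rate of vanishing on $\pr K$. A version for arbitrary $\omega_K$ is given in Theorem~\ref{t:precise}. Neither the threshold $\pi/\ell(K)$ nor the condition on $\omega_K$ can be improved; see Remarks~\ref{r:window} and~\ref{r:rough}.

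\subsection{Exact asymptotics in hyperbolic situations}

Our second result shows that the constant $2/(\pi\Ups)$ is optimal. It is in fact the exact growth rate, at every frequency, in the two following situations:
\begin{itemize}
\item[(A)] $n=2$, the geodesic flow is Anosov (for instance, the curvature is negative), and $b\not\equiv0$;
\item[(B)] $M$ has constant curvature $-1$, and every horocycle in $M$ meets $\{b>0\}$.
\end{itemize}
Here horocycles are curves, namely the images of the straight lines contained in horospheres.

\begin{theorem}\label{t:exact}
Assume that $b$ satisfies \eqref{e:mod}, that GCC fails, and that {\rm(A)} or {\rm(B)} holds. Then
\[
\lim_{s\to\pm\infty}\frac{R(s)}{\log|s|}=\frac{2}{\pi\Ups(S)} .
\]
\end{theorem}

On a compact hyperbolic surface, every nonzero H\"older damping that violates GCC therefore satisfies $R(s)\sim\frac2\pi\log|s|$, whatever its size and its support. Case (B) applies to $b=\dist(\cdot,\Gamma)$ when $\Gamma$ is a closed geodesic, which gives optimality in every dimension.

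One might expect the same formula on all hyperbolic manifolds. This is false.

\begin{theorem}\label{t:counter}
Let $M$ have curvature $-1$ and dimension $n\ge3$, and let it contain a closed embedded two-sided totally geodesic hypersurface. There is a nonzero $b\in C^\infty(M;\R_+)$ such that $\Ups(S)=1$ and
\[
\limsup_{s\to\pm\infty}\frac{R(s)}{\log|s|}\ge\frac{8}{3\pi}>\frac2\pi .
\]
\end{theorem}

Such manifolds exist in all dimensions \cite{Mi}. One question is left open: outside cases (A) and (B), we do not know whether the constant $1/(\pi\Ups)$ that we obtain at \emph{individual} frequencies can be replaced by $2/(\pi\Ups)$.

\subsection{Earlier resolvent estimates}

\paragraph{Lower bounds.}
The idea of deducing a logarithmic lower bound from the propagation of a coherent state is due to Bony, Burq and Ramond \cite{BBR}. It was adapted to damped waves in \cite{Le}. Lyapunov exponents also enter the lower bounds of \cite{DW}, which concern complex frequencies.

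Near a hyperbolic closed geodesic on a surface, Eswarathasan and Nonnenmacher \cite[Proposition~1.9]{EN} construct quasimodes of relative width $(\pi\Ups+\eps)/\log\lambda$ at every frequency. They average Gaussian beams in time, following Vergini and Schneider; see also \cite{Br,ES}. The bound $1/(\pi\Ups)$ in Theorem~\ref{t:lower} extends this width to arbitrary invariant sets in any dimension.

\paragraph{Upper bounds.}
The estimate $R(s)=O(\log|s|)$ is known for smooth dampings and small hyperbolic undamped sets \cite{Ch,CSVW,Ri}. On negatively curved surfaces it holds for all nonzero smooth dampings, by the work of Jin \cite{Ji} and of Dyatlov, Jin and Nonnenmacher \cite{DJN}. These two papers rely on the strategy of \cite{DJ} and on the fractal uncertainty principle of Bourgain and Dyatlov \cite{BD18}. The higher dimensional principle is due to Cohen \cite{Co}, and Kim and Miller \cite{KM} applied it to eigenfunctions on hyperbolic manifolds. To our knowledge, the constant in front of the logarithm had not been determined.

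\paragraph{Rough dampings.}
For dampings that vanish logarithmically on product manifolds, precise results are given in \cite{Sh} and the references therein.

\subsection{Outline and ideas of the proofs}

The model is the operator $\partial_t$ on an interval of length $T$, with a boundary condition at one end. Its inverse has norm $2T/\pi$. We show that the damped wave operator behaves like this model with $T=\Ups^{-1}\log\lambda$.

Section~\ref{s:scalar} reduces the problem to a scalar operator, and Section~\ref{s:abstract} relates the lifetime of waves to the resolvent with sharp constants. In Section~\ref{s:coherent} we propagate a coherent state, both forward and backward, near a generic orbit of an invariant measure. A small displacement of its center prevents it from coming back to itself. Theorem~\ref{t:lower} follows in Section~\ref{s:lower}.

In Section~\ref{s:upper} we prove that, in cases (A) and (B), all waves die just after the time $T$. A surviving wave dissipates very little at most times. As in \cite{DJ,DJN}, this confines it to a set that is porous in the stable direction, and a solution of the adjoint equation is confined likewise in the unstable direction. We use porosity only at scales comparable to $\lambda^{-1/2}$. At these scales the geometry is linear and almost no time is lost. Section~\ref{s:counter} proves Theorem~\ref{t:counter}. The appendices contain the semiclassical calculus and the uncertainty principle that we need.

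Throughout, $h=1/\lambda\to0$ and $p(x,\xi)=|\xi|_x$. The flow $\varphi^t$ is extended to $T^*M\setminus0\simeq S^*M\times\R_+^*$ as the flow of $H_p$, which acts trivially on the second factor. We use the Sasaki metric on $S^*M$. The orthogonal complement of $H_p$ is then the invariant contact hyperplane, and $d\varphi^t$ has the same singular values as its inverse. We fix $\chi_0,\chi_1\in C_c^\infty((\frac12,2);[0,1])$, with $\chi_1=1$ near $1$ and $\chi_0=1$ near $\supp\chi_1$, and we also write $\chi_0$ for $\chi_0(p)$.

\section{Reduction to a scalar first order operator}\label{s:scalar}

On $L^2(M)$, set
\[
\Lambda=\sqrt{-\Delta+m},\qquad Q=\Lambda-\tfrac i2b,\qquad U(t)=e^{-itQ},\qquad \dd(s)=\inf_{\|u\|=1}\|(Q-s)u\| .
\]

\begin{lemma}\label{l:scalar}
The function $\dd$ is bounded on $\R_+$, and $1/R(s)=\dd(s)+O(1/s)$ as $s\to+\infty$.
\end{lemma}

\begin{proof}
By the Weyl law with remainder, the gaps in the spectrum of $\Lambda$ are bounded. Hence so is $\dd$.

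Put $B=ib/2$. As in \cite[Section 2]{Le}, the isometry $(u_0,u_1)\mapsto(\Lambda u_0-iu_1,-\Lambda u_0-iu_1)/\sqrt2$ transforms $-i\A$ into
\[
\mathcal P=\begin{pmatrix}\Lambda+B&B\\ B&-\Lambda+B\end{pmatrix}\quad\text{on }L^2(M;\mathbb C^2).
\]
If $m=0$, then $\mathcal P$ has in addition a zero orthogonal summand of dimension one. Since $\mathcal P$ has compact resolvent, it suffices to prove that $\dd'(s):=\inf_{\|V\|=1}\|(\mathcal P-s)V\|$ equals $\dd(s)+O(1/s)$.

By complex conjugation, $Q$ may be replaced by $\Lambda+B$ in the definition of $\dd$. The operator $D=-\Lambda+B-s$ satisfies $\|D^{-1}\|\le1/s$. Testing with $V=(u,-D^{-1}Bu)$ gives $\dd'\le\dd+C/s$. Conversely, let $V=(u,v)$ be a unit vector with $(\mathcal P-s)V=(f_1,f_2)$ bounded. Then $v=D^{-1}(f_2-Bu)=O(1/s)$ and $(\Lambda+B-s)u=f_1+O(1/s)$. Hence $\dd\le\dd'+C/s$.
\end{proof}

We shall often use the dissipation identities
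\begin{equation}\label{e:dissip}
\frac d{dt}\|U(t)u\|^2=-\|\sqrt b\,U(t)u\|^2,\qquad \|\sqrt b\,u\|^2=-2\operatorname{Im}\langle(Q-s)u,u\rangle .
\end{equation}
If $b'$ is another damping, the definition of $\dd$ and the Duhamel formula give, for $t\ge0$,
\begin{gather}
|\dd_b(s)-\dd_{b'}(s)|\le\tfrac12\|b-b'\|_\infty,\qquad \|U_b(t)-U_{b'}(t)\|\le\tfrac t2\|b-b'\|_\infty,\label{e:perturb}\\
\|U(t)w-e^{-it\Lambda}w\|\le\frac12\int_0^t\|b\,e^{-i\tau\Lambda}w\|\,d\tau .\label{e:duhamel}
\end{gather}

\section{From lifetimes of waves to resolvent estimates}\label{s:abstract}

The first lemma is a frequency-localized form of Wei's sharp Gearhart--Pr\"uss inequality \cite{We}; see also \cite{HS}. Like those in \cite{BZ,Le}, its proof uses the Plancherel theorem in time.\footnote{The constant $\pi/2$ comes from Wirtinger's inequality. By the same inequality, the infimum in \cite[Lemma B.5]{Le} is $\pi^2/4$ rather than $2$. The estimate \eqref{e:Le} remains true, since it follows from Theorem~\ref{t:lower}.}

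\begin{lemma}\label{l:wei}
Let $b,T,L$ and a unit vector $w\in D(\Lambda)$ depend on $\lambda$. Assume that $LT\to+\infty$, that $\|(\Lambda-\lambda)w\|\le cL$ for a fixed $c<1$, and that $\sup_{0\le t\le T}\|U(t)w-e^{-it\Lambda}w\|\to0$. Then
\[
\limsup_{\lambda\to+\infty}\ T\inf_{|s-\lambda|\le L}\dd(s)\le\frac\pi2 .
\]
\end{lemma}

\begin{proof}
Fix $c<c'<1$ and an even function $\phi\in C_c^\infty((-1,1);[0,1])$ equal to $1$ on $[-c',c']$. By the spectral theorem, $q:=\|\phi((\Lambda-\lambda)/L)w\|$ satisfies $q^2\ge1-(c/c')^2>0$. The multiplier $\Phi=\phi(D_t/L)$ is a contraction of $L^2(\R;L^2(M))$. It is the convolution with $Lk(Lt)$, where $k$ is a Schwartz function.

Put $u(t)=e^{it\lambda}U(t)w$ for $t\ge0$, and $u^0(t)=e^{-it(\Lambda-\lambda)}w$. Then $\|(\Phi u^0)(t)\|=q$ for all $t$. For $f\in L^2(\R)$, write $f_T=T^{-1/2}f(\cdot/T)$. If $\supp f\subset[0,1]$, then
\begin{equation}\label{e:w1}
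\|\Phi(f_Tu)-f_T\,\Phi u^0\|\le o(1)+\int|k(\tau)|\,\big\|f(\cdot-\tfrac{\tau}{LT})-f\big\|_{L^2}\,d\tau\to0 .
\end{equation}
If $\supp f\subset[1,\infty)$, then
\begin{equation}\label{e:w2}
\|\one_{[0,T]}\Phi(f_Tu)\|\le\int|k(\tau)|\,\big\|f(\cdot-\tfrac{\tau}{LT})\big\|_{L^2(0,1)}\,d\tau\to0 .
\end{equation}

Let $\psi(t)=\sin(\pi t/2)$ on $[0,1]$. Let $\psi$ decrease linearly to $0$ on $[1,1+D]$, and let it vanish elsewhere. We have $(D_t+Q-\lambda)(\psi_Tu)=-iT^{-1}(\psi')_Tu$. Denoting by $\dd_*$ the infimum in the statement, the Plancherel theorem gives
\[
T\dd_*\,\|\Phi(\psi_Tu)\|\le\|\Phi((\psi')_Tu)\| .
\]
Split $\psi$ and $\psi'$ at $t=1$, and apply \eqref{e:w1} and \eqref{e:w2}. This yields
\[
T\dd_*\Big(\frac q{\sqrt2}-o(1)\Big)\le\frac\pi2\,\frac q{\sqrt2}+D^{-1/2}+o(1).
\]
Since $D$ is arbitrary, the lemma follows.
\end{proof}

The second lemma is a converse, with the same constant.

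\begin{lemma}\label{l:converse}
Let $u_0\in D(\Lambda)$ be a unit vector. Put $r=\|(Q-s)u_0\|$ and $\eta=\|U(T)u_0\|$. Then
\[
\sqrt{1-\eta^2}\le\frac2\pi\,rT+\sqrt{2rT\eta}.
\]
\end{lemma}

\begin{proof}
Let $u(t)=e^{its}U(t)u_0$ and $y(t)=\sqrt b\,u(t)$. Applying \eqref{e:dissip} to $u$ and to $\partial_tu$, we find
\[
\int_0^T\|y\|^2dt=1-\eta^2,\qquad\int_0^T\|y'\|^2dt\le r^2,\qquad\|y(T)\|^2\le2r\eta .
\]
Conclude by Wirtinger's inequality $\|y-y(T)\|_{L^2(0,T)}\le\frac{2T}\pi\|y'\|_{L^2(0,T)}$.
\end{proof}

\section{Coherent states up to the Ehrenfest time of a measure}\label{s:coherent}

Given $w_*\in C^\infty(M)$ and a compactly supported function $g$ of bounded variation on $\R$, set
\[
w_g=\int g(t)\,e^{-it(\Lambda-\lambda)}w_*\,dt .
\]
Then
\begin{equation}\label{e:shift}
e^{-it(\Lambda-\lambda)}w_g=w_{g(\cdot-t)},\qquad(\Lambda-\lambda)w_g=-i\,w_{g'}\quad\text{if }g\in H^1(\R).
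\end{equation}
We now choose $w_*$ so that $g\mapsto w_g$ is almost an isometry, with values in functions concentrated near $\pr K$.

\begin{proposition}\label{p:channel}
Let $\mu$ be an ergodic probability measure on $K$. Let $\Ups'>\Ups(\mu)$, $\kappa\in(0,\frac12)$ and
\begin{equation}\label{e:T}
T=\frac{1-2\kappa}{\Ups'}\log\lambda .
\end{equation}
Put $\tau=T$ if $\Ups(\mu)>0$, and fix any $\tau\in(0,\ell(K))$ if $\Ups(\mu)=0$. For large $\lambda$, one can choose $w_*$ so that the following holds, uniformly in $g$ such that $\sup|g|+\Var g\le(\log\lambda)^2$.
\begin{enumerate}
\item[(a)] If $\supp g\subset[0,T]$, then $\one_{\{\dist(\cdot,\pr K)\ge h^\kappa\}}w_g$ and $(1-\chi_1(h\Lambda))w_g$ are $O(h^\infty)$ in $L^2(M)$.
\item[(b)] If $\supp g\subset[0,\tau]$, then $\|w_g\|^2=\|g\|_{L^2}^2+O(h^{1/4})$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $\Ups_0=\Ups(\mu)$. Choose $\eps>0$ such that $\Ups_0+20\eps\le\Ups'$, and also $\eps<\Ups_0$ if $\Ups_0>0$. Set
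\[
P(t)=e^{(\Ups_0+\eps)|t|},\qquad E=e^{\eps T},\qquad r_1=E\sqrt h,\qquad r_2=E^3\sqrt h .
\]
Then $r_1=h^\delta$ with a fixed $\delta\in[\frac9{20},\frac12)$, and
\begin{equation}\label{e:small}
P(T/2)\,r_2\le h^\kappa E^{-6}.
\end{equation}

\medskip\noindent\textbf{Step 1: choice of an orbit.}
Fix $t_0$ so large that $\int\log(8\|d\varphi^{t_0}\|)\,d\mu<(\Ups_0+\eps)t_0$. For $\rho_0\in K$ and $k\in\mathbb Z$, put $\rho_k=\varphi^{kt_0}\rho_0$ and $m_k=8\|d\varphi^{t_0}(\rho_k)\|\ge8$. By Birkhoff's theorem for $\varphi^{t_0}$, the points $\rho_0$ such that, for some $C$,
\[
m_0\cdots m_{k-1}\le CP(kt_0)\quad\text{and}\quad m_{-1}\cdots m_{-k}\le CP(kt_0)\qquad\text{for all }k\ge1
\]
form a set of positive measure. We fix such a point. If $\Ups_0>0$, Oseledets' theorem allows us to assume in addition that there is a unit vector $v\in T_{\rho_0}S^*M$ with
\begin{equation}\label{e:osel}
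|d\varphi^tv|\ge ce^{(\Ups_0-\eps)t},\qquad|d\varphi^{-t}v|\le Ce^{-(\Ups_0-\eps)t},\qquad t\ge0 .
\end{equation}
The component of $d\varphi^tv$ along $H_p$ is constant, so it vanishes.

On a ball of fixed radius around $\rho_k$, we have $\|d\varphi^{t_0}\|\le m_k/4$ and $\|d\varphi^{-t_0}\|\le m_{k-1}/4$. By induction and \eqref{e:small}, $\varphi^t$ is $CP(t)$-Lipschitz on $B(\rho_0,r_2)$ for $|t|\le T/2$.

Let $\rho(\sigma)$ be a smooth unit speed curve with $\rho(0)=\rho_0$. Let $V_k$ and $W_k$ be the maximal speed and acceleration of $\sigma\mapsto\varphi^{kt_0}\rho(\sigma)$ on $|\sigma|\le r_2$. They satisfy $V_{k+1}\le m_kV_k$ and $W_{k+1}\le m_kW_k+CV_k^2$, and similarly for negative times. Since $m_k\ge8$, summing a geometric series gives
\begin{equation}\label{e:second}
|\partial_\sigma^2\,\varphi^t\rho(\sigma)|\le CP(t)^2,\qquad|\sigma|\le r_2,\quad|t|\le T/2 .
\end{equation}

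\medskip\noindent\textbf{Step 2: localization.}
Let $\rho\in S^*M$ with $\dist(\rho,\rho_0)\le r_2$. Take normal coordinates in which $\rho=(0,e_1)$, with $e_1$ the first basis vector. Fix a nonzero $f\in C_c^\infty(\R^n;\R_+)$ and set
\[
u(0)=h^{-n/4}f(x/\sqrt h)\,e^{ix_1/h},\qquad u(t)=e^{-it(\Lambda-\lambda)}u(0).
\]
For $r\ge h^\delta$, let $a_{\rho',r}\in S_\delta$ be a standard bump function equal to $1$ on $B(\rho',r)$ and supported in $B(\rho',2r)$. We say that $w$ is localized in $B(\rho',r)$ if $w=\Op(a_{\rho',r})w+O(h^\infty)$.

The state $u(0)$ is localized in $B(\rho,r_1)$. Suppose that $u(kt_0)$ is localized in $B(\varphi^{kt_0}\rho,r)$, with $r$ small. By \eqref{e:egorov}, $u((k+1)t_0)$ is then localized in $B(\varphi^{(k+1)t_0}\rho,m_kr)$. Each step multiplies the previous error by a constant and adds a uniform $O(h^\infty)$, and there are $O(\log\lambda)$ steps. Arguing in the same way for negative times, we get that
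\begin{equation}\label{e:loc}
u(t)\text{ is localized in }B(\varphi^t\rho,\,C_0P(t)r_1),\qquad|t|\le T/2 .
\end{equation}

\medskip\noindent\textbf{Step 3: avoiding returns.}
We claim that $\rho$ can be chosen so that, for a large constant $C_1$,
\begin{equation}\label{e:noreturn}
\dist(\varphi^t\rho,\varphi^{-t}\rho)>5C_0P(t)r_1\qquad\text{for }C_1r_1\le t\le\tau/2 .
\end{equation}
For $t$ below a small constant $t_*$, this holds for any $\rho$. If $\Ups_0=0$, it holds with $\rho=\rho_0$, because $\tau<\ell(K)$.

Assume that $\Ups_0>0$. We look for $\rho=\rho(\sigma)$ with $|\sigma|\le r_2$, on a curve such that $\rho'(0)=v$. Cover $[t_*,T/2]$ by $O(T)$ consecutive closed intervals of small fixed length. Consider one of them, $I$, on which \eqref{e:noreturn} fails for some $\sigma$. By \eqref{e:small}, there is $t\in I$ with $\dist(\varphi^t\rho_0,\varphi^{-t}\rho_0)\le h^\kappa$. Hence all the points $\varphi^{\pm t}\rho(\sigma)$, with $t\in I\cap[0,T/2]$ and $|\sigma|\le r_2$, lie in one flow box taken from a fixed finite family. Let $z$ denote its transversal coordinates. The function
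\[
\Phi(\sigma)=z(\varphi^t\rho(\sigma))-z(\varphi^{-t}\rho(\sigma))
\]
does not depend on $t\in I$. We check that
\begin{equation}\label{e:Phi}
|\Phi'(0)|\ge cP(t)/E .
\end{equation}
For $t$ larger than a constant, this follows from \eqref{e:osel}, since $dz$ is uniformly injective on the contact hyperplane. There remain finitely many fixed intervals. One of them can occur for arbitrarily small $h$ only if it contains a time $t$ with $\varphi^t\rho_0=\varphi^{-t}\rho_0$. In that case $d\varphi^tv\ne d\varphi^{-t}v$, since otherwise $v$ would be periodic. So $\Phi'(0)\neq0$, and \eqref{e:Phi} holds again.

By \eqref{e:second} and \eqref{e:small}, $\Phi'(\sigma)-\Phi'(0)=o(P(t)/E)$. The component of $\Phi$ along $\Phi'(0)$ is therefore monotone, with derivative at least $cP(t)/E$. A failure of \eqref{e:noreturn} on $I$ forces $|\Phi(\sigma)|\le CP(t)r_1$, so it occurs on a set of $\sigma$ of measure $O(Er_1)=O(r_2/E)$. The union of these sets has measure $O(Tr_2/E)=o(r_2)$. This proves the claim.

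\medskip\noindent\textbf{Step 4: computation of the norms.}
Let $\mathcal C(t)=\langle u(t),u(0)\rangle=\langle u(t/2),u(-t/2)\rangle$. By \eqref{e:loc} and \eqref{e:noreturn}, $\mathcal C(t)=O(h^\infty)$ for $2C_1r_1\le|t|\le\tau$.

Near $\rho$, the symbol of $h\Lambda$ is $\xi_1+O(|x|^2+|\xi-e_1|^2+h)$. So for $|t|\le2C_1r_1$, the function $h^{-n/4}f((x-te_1)/\sqrt h)e^{ix_1/h}$ solves the equation of $u$ up to an error $O(r_1^2/h)$ in $L^2$. It thus differs from $u(t)$ by $O(r_1^3/h)$. Therefore
\[
\int_{|t|\le2C_1r_1}\mathcal C(t)\,dt=c_0\sqrt h+O(r_1^4/h)=c_0\sqrt h+O(h^{4/5}),\qquad c_0=\iint f(y-te_1)f(y)\,dy\,dt>0 .
\]
Take $w_*=(c_0\sqrt h)^{-1/2}u(-T/2)$. Property (a) follows from \eqref{e:loc} and \eqref{e:small}. For (b), write
\[
\|w_g\|^2=\frac1{c_0\sqrt h}\int G(t)\,\mathcal C(t)\,dt,\qquad G(t)=\int g(t+t')\overline{g(t')}\,dt' .
\]
The function $G$ is supported in $[-\tau,\tau]$, and $|G(t)-G(0)|\le|t|\sup|g|\Var g$. The error in (b) is thus $O(h^{3/10})$ times a power of $\log\lambda$.
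\end{proof}

\section{From long time propagation to lower resolvent bounds}\label{s:lower}

Theorem~\ref{t:lower} follows from the next statement by letting $\kappa\to0$ and $\Ups'\to\Ups(K)$.

\begin{theorem}\label{t:precise}
Let $b\in L^\infty(M;\R_+)$, $\Ups'>\Ups(K)$ and $\kappa\in(0,\frac12)$, and define $T$ by \eqref{e:T}. For every fixed $L>\pi/\ell(K)$,
\begin{equation}\label{e:precise}
\frac1{R_L(\lambda)}\le\frac{\pi+o(1)}{2T}+\frac12\,\omega_K(\lambda^{-\kappa}).
\end{equation}
If $\Ups(K)>0$, then \eqref{e:precise} holds whenever $L=L(\lambda)$ satisfies $L\log\lambda\to+\infty$, and moreover
\begin{equation}\label{e:precise2}
\frac1{R(\lambda)}\le\frac{\pi+o(1)}{T}+\frac12\,\omega_K(\lambda^{-\kappa}).
\end{equation}
\end{theorem}

\begin{proof}
Choose an ergodic measure $\mu$ on $K$ with $\Ups(\mu)<\Ups'$. Let $b'=b\,\one_{\{\dist(\cdot,\pr K)\ge h^\kappa\}}$, so that $\|b-b'\|_\infty\le\omega_K(h^\kappa)$. By Lemma~\ref{l:scalar} and \eqref{e:perturb}, it suffices to bound $\dd_{b'}$. By Proposition~\ref{p:channel}, $b'w_g=O(h^\infty)$ whenever $\supp g\subset[0,T]$.

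If $\Ups(\mu)>0$, take $g=\one_{[0,T]}\sin(\pi t/T)$. Then \eqref{e:shift} and property (b) give $\dd_{b'}(\lambda)\le(\pi+o(1))/T$. This proves \eqref{e:precise2}.

We turn to \eqref{e:precise}. If $\Ups(\mu)>0$, we may assume that $L\le1$, and we put $\tau'=2\pi/L=o(T)$. If $\Ups(\mu)=0$, we fix $\tau'=\tau\in(\pi/L,\ell(K))$. In both cases, let
\[
g=\one_{[0,\tau']}\sin(\pi t/\tau'),\qquad w=w_g/\|w_g\| .
\]
Then $\|(\Lambda-\lambda)w\|=(1+o(1))\pi/\tau'\le cL$ for some $c<1$. By \eqref{e:shift} and \eqref{e:duhamel}, $U_{b'}(t)w=e^{-it\Lambda}w+O(h^\infty)$ for $0\le t\le T-\tau'$. Lemma~\ref{l:wei}, applied with the time $T-\tau'\sim T$, concludes the proof.
\end{proof}

\begin{remark}[Length of the windows]\label{r:window}
By \eqref{e:dissip}, $\dist(s,\operatorname{Sp}\Lambda)\le\dd(s)+(\|b\|_\infty\dd(s)/2)^{1/2}$. Hence $R(s)$ stays bounded as $s\to+\infty$ at a fixed distance from $\operatorname{Sp}\Lambda$. On the round sphere, the gaps of $\operatorname{Sp}\Lambda$ tend to $1$, while $\ell(K)=2\pi$. The second part of Theorem~\ref{t:lower} thus fails for every $L<\pi/\ell(K)$.
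\end{remark}

\begin{remark}[Rate of vanishing]\label{r:rough}
Let $K$ be a closed orbit, $\Gamma=\pr K$, $D>0$ and $0<\beta\le1$. Let $b$ be continuous, positive outside $\Gamma$, and equal to $D|\log\dist(\cdot,\Gamma)|^{-\beta}$ near $\Gamma$.

If $\|u\|=1$ and $\|(Q-s)u\|\le1$, then $\|u\|_{H^1}\le Cs$. By the trace inequality on hypersurfaces, the mass of $u$ within distance $r$ of $\Gamma$ is $O(rs)$. Taking $r=1/(s\log s)$ and using \eqref{e:dissip}, we obtain
\[
R(s)\le(2/D+o(1))(\log s)^\beta .
\]
Together with \eqref{e:precise}, this gives $R_L(\lambda)\asymp(\log\lambda)^\beta$ for $L>\pi/\ell(K)$. The logarithmic bound is thus false for $\beta<1$. For $\beta=1$ it holds, but with a constant that tends to $0$ as $D\to+\infty$.
\end{remark}

\section{From fractal uncertainty to upper resolvent bounds}\label{s:upper}

In this section we make the assumptions of Theorem~\ref{t:exact} and write $\Ups=\Ups(S)>0$. The main step is the following statement.

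\begin{theorem}\label{t:cutoff}
For every $\eps>0$, we have $\|U(t)\chi_1(h\Lambda)\|\to0$ as $h\to0$, uniformly for $t\ge(1+\eps)\Ups^{-1}\log(1/h)$.
\end{theorem}

Fix $\eps\in(0,1)$ and set
\[
N=\frac{1+\eps}{2\Ups}\log(1/h).
\]
Since $\eps$ is arbitrary, it suffices to treat $t=(2+\eps)N$. Mollifying in charts gives a function $b_h\ge0$ with $|\partial^\alpha b_h|\le C_\alpha h^{-|\alpha|/4}$ and $\|b-b_h\|_\infty\le\omega(Ch^{1/4})$. By \eqref{e:mod} and \eqref{e:perturb}, we may take $U=U_{b_h}$ in the proof of Theorem~\ref{t:cutoff}.

\subsection{Classical estimates}

Let $J_t(\rho)\ge1$ be the Hilbert--Schmidt norm of $d\varphi^t(\rho)$ on $TS^*M$, and put
\[
\theta_t=\log\big(\sqrt h\,J_t\big).
\]
Thus $\theta_t(\rho)$ is bounded when $t$ is close to the local Ehrenfest time of $\rho$. Functions on $M$ or $S^*M$ are regarded as homogeneous functions of degree $0$ on $T^*M\setminus0$.

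Let $E^u$ and $E^s$ be the unstable and stable bundles. In both cases (A) and (B), the flow is conformal on $E^u$. So for $s,t\ge0$ and $v\in E^u$,
\begin{equation}\label{e:J}
|d\varphi^tv|\asymp J_t|v|,\qquad J_{t+s}\asymp(J_s\circ\varphi^t)\,J_t,\qquad J_t\ge ce^{ct},\qquad J_{-t}\circ\varphi^t=J_t .
\end{equation}
Each statement below has a time-reversed version, obtained through $(x,\xi)\mapsto(x,-\xi)$.

\begin{lemma}\label{l:deriv}
For $0\le s\le t$ and $|\alpha|\ge1$, we have, in charts,
\[
|\partial^\alpha\varphi^t|\le C_\alpha J_t^{|\alpha|},\qquad|\partial^\alpha(\theta_t\circ\varphi^{-s})|\le C_\alpha\max(J_{-s},J_{t-s})^{|\alpha|}.
\]
In particular, the functions $1/J_t$ are uniformly Lipschitz. Moreover, $|d\theta_t(w)|\le C(1+t)|w|$ for $w\in E^s\oplus\R H_p$.
\end{lemma}

\begin{proof}
We argue by induction on $|\alpha|$. For $|\alpha|\ge2$ and an integer $j$, the chain rule gives
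\[
\partial^\alpha\varphi^{j+1}=d\varphi^1(\varphi^j)\,\partial^\alpha\varphi^j+O(J_j^{|\alpha|}).
\]
By \eqref{e:J}, it follows that $|\partial^\alpha\varphi^k|\le C\sum_{j<k}J_kJ_j^{|\alpha|-1}\le CJ_k^{|\alpha|}$. Noninteger times follow by composition. For a second derivative with one direction in $E^s\oplus\R H_p$, the source term is only $O(J_j)$. The same sum is then $O(kJ_k)$, which proves the last assertion.

Next, $J_t\circ\varphi^{-s}$ is the norm of $d\varphi^{t-s}(d\varphi^{-s})^{-1}$. The inverse here is the identity on $\R H_p$ and a symplectic adjoint on the contact hyperplane. It is thus linear in $d\varphi^{-s}$, with coefficients that are smooth in $\rho$ and $\varphi^{-s}\rho$. Derivatives of order $|\alpha|$ of the product are therefore bounded by $CJ_{t-s}J_{-s}\max(J_{-s},J_{t-s})^{|\alpha|}$. Since $J_{t-s}J_{-s}\asymp J_t\circ\varphi^{-s}$, the second estimate follows.
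\end{proof}

By an \emph{unstable arc} we mean an arc of a strong unstable leaf in case (A), and a straight segment of such a leaf in case (B). The flow maps unstable arcs to unstable arcs.

\begin{lemma}\label{l:gamma}
There are $\gamma\in C_c^\infty(\{b>0\};[0,1])$ and $\nu\in(0,1)$ such that:
\begin{enumerate}
\item[(i)] every unstable arc of length $1/\nu$ contains a point on whose $\nu$-neighborhood $\gamma=1$;
\item[(ii)] for small $h$, if $\log J_N(\rho)\le\Ups N/(1+\eps/2)$, then $\frac1N\int_0^N\gamma^2(\varphi^t\rho)\,dt\ge\nu$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take an increasing sequence of cutoffs $\gamma_j$ such that every compact subset of $\{b>0\}$ is eventually contained in $\{\gamma_j=1\}$. We show that $(\gamma,\nu)=(\gamma_j,1/j)$ works for large $j$.

In case (A) every strong unstable leaf is dense \cite{An}, and in case (B) every horocycle meets $\{b>0\}$. So (i) follows by compactness of the unit sphere bundle of $E^u$.

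If (ii) fails for infinitely many $j$, we obtain orbit segments of lengths $N_j\to\infty$, starting at points $\rho_j$, that violate it. A subsequence of their empirical measures converges to an invariant measure $\mu$ that gives no mass to $\{b>0\}$. Hence $\supp\mu\subset S$. By \eqref{e:J}, for every $t_0\ge1$,
\[
\log J_N(\rho)\ge\frac1{t_0}\int_0^N\log J_{t_0}(\varphi^t\rho)\,dt-\frac{CN}{t_0}-Ct_0 .
\]
By subadditivity, $t_0^{-1}\int\log J_{t_0}\,d\mu\ge\Ups(\mu)\ge\Ups$. Hence $\liminf N_j^{-1}\log J_{N_j}(\rho_j)\ge\Ups-C/t_0$. This is a contradiction when $t_0$ is large.
\end{proof}

We now define the symbols that detect the damping. Let $A$ be a large parameter, independent of $h$, and let $C_*$ be a constant to be fixed in Lemma~\ref{l:holes}. Take $\phi\in C_c^\infty(\R;[0,1])$ equal to $1$ on $\{|\theta|\le\log A+C_*\}$. Take $\tilde\phi\in C^\infty(\R;[0,1])$ equal to $1$ on $\{\theta\le\log A+C_*\}$ and to $0$ near $+\infty$. Set
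\[
g_\tau^\pm=\phi(\theta_{\pm\tau})+\frac1N\tilde\phi(\theta_{\pm N}),\qquad
a^\pm=\int_0^Ng^\pm_\tau\cdot(\gamma^2\circ\varphi^{\pm\tau})\,d\tau .
\]
The first term of $g^\pm_\tau$ selects the times close to the local Ehrenfest time. The second accounts for the orbits whose Ehrenfest time exceeds $N$.

\begin{lemma}\label{l:holes}
There are $C_*,\nu_1>0$, independent of $A$, such that the following holds for small $h$. Every unstable arc of length $r\in[A^{-1}\sqrt h,A\sqrt h]$ contains the center of a ball of radius $\nu_1r$ on which $a^+\ge\nu/2$.
\end{lemma}

\begin{proof}
Let $\rho$ be a point of the arc. Choose $t>0$ such that $J_t(\rho)=c_1/r$, where $c_1$ is a small constant. Since $1/J_t$ is uniformly Lipschitz, $J_t\asymp1/r$ on $B(\rho,2r)$. By \eqref{e:J}, for $t'=t+C$ with $C$ large, the image of the arc by $\varphi^{t'}$ has length at least $1/\nu$. Moreover, $J_\tau\asymp1/r$ on $B(\rho,2r)$ for $|\tau-t'|\le1$. All these constants are independent of $A$.

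Lemma~\ref{l:gamma}(i) now gives a ball $\mathcal B$ of radius $\nu_1r$, centered on the arc, such that
\[
\gamma\circ\varphi^\tau=1\quad\text{and}\quad|\theta_\tau|\le\log A+C\qquad\text{on }\mathcal B,\text{ for }t'-\nu/2\le\tau\le t' .
\]
If $t'\le N$, the first term of $g^+_\tau$ gives $a^+\ge\nu/2$ on $\mathcal B$, provided $C_*\ge C$. If $t'>N$, then $\theta_N\le\log A+C_*$ on $\mathcal B$ for a suitable $C_*$, by \eqref{e:J}. For small $h$, Lemma~\ref{l:gamma}(ii) then applies on $\mathcal B$, and the second term gives $a^+\ge\nu$.
\end{proof}

\subsection{An averaged energy estimate}

The class $S_{1/2}$ and its calculus are described in Appendix~\ref{s:calculus}. In this subsection, constants may depend on $A$.

\begin{lemma}\label{l:energy}
The symbols $\chi_0a^\pm$ belong to $S_{1/2}$. For $\|u_0\|\le1$,
\[
\int_N^{2N}\|\Op(\chi_0a^-)U(t)u_0\|^2dt+\int_N^{2N}\|\Op(\chi_0a^+)U(t)^*u_0\|^2dt\le C\sqrt N .
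\]
\end{lemma}

\begin{proof}
The two terms are exchanged by time reversal, so we treat the first. For $0\le s\le N$, put
\[
a_s=\int_s^N\big(g^-_\tau\cdot(\gamma^2\circ\varphi^{-\tau})\big)\circ\varphi^s\,d\tau,\qquad G_s=g_s^-\circ\varphi^s .
\]
Then $a_0=a^-$, $a_N=0$ and $\partial_sa_s=H_pa_s-\gamma^2G_s$.

We first check the symbol estimates. On the support of $\phi(\theta_{-\tau}\circ\varphi^s)$, we have $J_sJ_{s-\tau}\le Ch^{-1/2}$. On the support of $\tilde\phi(\theta_{-N}\circ\varphi^s)$, we have $J_sJ_{s-N}\le Ch^{-1/2}$. By Lemma~\ref{l:deriv}, each derivative of the integrand thus costs at most $Ch^{-1/2}$. Furthermore, by \eqref{e:J}, at a given point the times $\tau$ such that $\theta_{-\tau}\circ\varphi^s\in\supp\phi$ form a set of bounded measure. So do the times $s$ such that $\theta_{-s}\circ\varphi^s=\theta_s\in\supp\phi$. It follows that $\chi_0a_s$ and $\chi_0G_s$ are bounded in $S_{1/2}$, and that
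\[
\int_0^N|\partial^\alpha(\chi_0G_s)|^2\,ds\le C_\alpha h^{-|\alpha|}.
\]
The Calder\'on--Vaillancourt theorem for symbols with values in $L^2(0,N)$ and the Cauchy--Schwarz inequality give
\begin{equation}\label{e:square}
\int_0^N\|\Op(\chi_0G_s)f\|\,ds\le C\sqrt N\,\|f\|,\qquad f\in L^2(M).
\end{equation}

Let $u(t)=U(t)u_0$. Fix $t\ge N$ and put $z(s)=\Op(\chi_0a_s)u(t-s)$. By Lemma~\ref{l:calculus},
\[
\partial_sz=\big(i\Lambda+\tfrac12b_h\big)z-\gamma\Op(\chi_0G_s)\gamma\,u(t-s)+O(h^{1/4}),
\]
and $\gamma z=\Op(\chi_0a_s)\gamma u(t-s)+O(h^{1/2})$. Since $b_h\ge0$ and $z(N)=0$, we deduce that
\[
\|z(0)\|^2\le C\int_0^N\|\Op(\chi_0G_s)\gamma u(t-s)\|\,\|\gamma u(t-s)\|\,ds+O(Nh^{1/4}).
\]
Integrate over $t\in[N,2N]$, take $t-s$ as a new variable, and apply \eqref{e:square}. The result is at most $C\sqrt N\int_0^\infty\|\gamma u(t)\|^2dt+o(1)$. This last integral is bounded by \eqref{e:dissip}, because $\gamma^2\le Cb_h$ for small $h$.
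\end{proof}

\subsection{Application of the uncertainty principle}

Fix $F\in C^\infty(\R;[0,1])$ with $F(0)=1$ and $F=0$ on $[\nu/2,\infty)$. Write $1=F(a)+a\tilde F(a)$ with $\tilde F$ smooth, and put $c^\pm=\chi_0^2F(a^\pm)\in S_{1/2}$.

\begin{lemma}\label{l:fup}
For fixed $A$, we have in operator norm
\begin{equation}\label{e:split}
\Op(\chi_0^2)=\Op(c^\pm)+\Op\big(\chi_0\tilde F(a^\pm)\big)\Op(\chi_0a^\pm)+o(1).
\end{equation}
Moreover, there are $C,\beta>0$, independent of $A$, such that
\begin{equation}\label{e:fup}
\limsup_{h\to0}\|\Op(c^+)\Op(c^-)\|\le CA^{-\beta}.
\end{equation}
\end{lemma}

\begin{proof}
By Lemma~\ref{l:blowup}, it suffices to prove the corresponding statements for each blow-up at a point $\rho_\infty$ with $p(\rho_\infty)\in[\frac12,2]$. In a blow-up, $\chi_0$ becomes a constant in $[0,1]$.

The tangent space at $\rho_\infty$ is the symplectic direct sum of $E^u\oplus E^s$ and of the plane $E^0$ spanned by $H_p$ and the radial vector field. The spaces $E^u$ and $E^s$ are isotropic. Choose linear symplectic coordinates $(x',x_n,\xi',\xi_n)$ in which $E^u$ is the $x'$-space and $E^s$ is the $\xi'$-space. This can be done with uniformly bounded distortion.

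By Lemma~\ref{l:deriv} and homogeneity, the derivatives of $a^+$ along $E^s\oplus E^0$ are $O(N)=o(h^{-1/2})$. This bundle is continuous, so the blow-up of $a^+$ is constant along $E^s\oplus E^0$. It is thus a function $f_+(x')$. In the same way, the blow-up of $a^-$ is a function $f_-(\xi')$.

By metaplectic covariance, functions of $a^+$ are now quantized as multiplication operators, and functions of $a^-$ as Fourier multipliers. The blow-up of \eqref{e:split} is therefore an exact identity. The blow-up of the operator in \eqref{e:fup} has norm at most $\|\one_{X_+}(x')\one_{X_-}(D_{x'})\|$, where $X_\pm=\{f_\pm<\nu/2\}\subset\R^{n-1}$.

Every segment parallel to $E^u$ is a limit of rescaled unstable arcs. In case (A) this holds because $E^u$ is a continuous line bundle, and in case (B) because the arcs have bounded curvature. By Lemma~\ref{l:holes}, $X_+$ is therefore porous on lines from scales $C/A$ to $A/C$, with constants independent of $A$. By time reversal, the same is true of $X_-$. Lemma~\ref{l:cohen} gives \eqref{e:fup}.
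\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:cutoff}]
Let $T_1=(2+\eps)N$. For unit vectors $u_0,v_0$, put $u(t)=U(t)\chi_1(h\Lambda)u_0$ and $v(t)=U(T_1-t)^*v_0$. For all $t\in[0,T_1]$,
\[
\langle U(T_1)\chi_1(h\Lambda)u_0,v_0\rangle=\langle u(t),v(t)\rangle .
\]
By Lemma~\ref{l:energy}, there is $t\in[N,(1+\eps)N]$ such that
\[
\|\Op(\chi_0a^-)u(t)\|^2+\|\Op(\chi_0a^+)v(t)\|^2\le\frac C{\eps\sqrt N}=o(1).
\]
Since $[\chi_0^2(h\Lambda),b_h]=O(h^{1/4})$, the Duhamel formula gives $u(t)=\Op(\chi_0^2)u(t)+o(1)$. Using \eqref{e:split}, we obtain
\[
\langle u(t),v(t)\rangle=\langle\Op(\chi_0^2)u(t),\Op(\chi_0^2)v(t)\rangle+o(1)=\langle\Op(c^-)u(t),\Op(c^+)v(t)\rangle+o(1),
\]
uniformly in $u_0$ and $v_0$. By \eqref{e:fup}, $\limsup_{h\to0}\|U(T_1)\chi_1(h\Lambda)\|\le CA^{-\beta}$. Since $A$ is arbitrary, the theorem follows.
\end{proof}

\subsection{End of the proof of Theorem~\ref{t:exact}}

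We return to the original damping $b$. By Lemma~\ref{l:scalar}, we must show that $\dd(\lambda)\log\lambda\to\pi\Ups/2$.

\medskip\noindent\textbf{Step 1: upper bound on $R$.}
Let $u_0$ be a unit vector with $\|(Q-\lambda)u_0\|=\dd(\lambda)$. Then $(\Lambda-\lambda)u_0=O(1)$, so $u_0=\chi_1(h\Lambda)u_0+O(h)$. For $T=(1+\eps)\Ups^{-1}\log\lambda$, Theorem~\ref{t:cutoff} gives $\|U(T)u_0\|\to0$. Lemma~\ref{l:converse} then gives $\liminf T\dd(\lambda)\ge\pi/2$, and $\eps$ is arbitrary.

\medskip\noindent\textbf{Step 2: lower bound on $R$ at every frequency.}
Let $\eps\in(0,1)$. Apply Proposition~\ref{p:channel} to $K=S$, with $\kappa$ and $\Ups'-\Ups>0$ so small that $T^+:=(1+\eps)T$ exceeds $(1+\eps/2)\Ups^{-1}\log\lambda$. Put $\tilde U(t)=e^{it\lambda}U(t)$.

Consider admissible functions $g$ supported in $[0,T]$ and bounded in $L^2$. Theorem~\ref{t:cutoff}, together with \eqref{e:mod}, \eqref{e:perturb}, \eqref{e:duhamel} and \eqref{e:shift}, gives uniformly
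\begin{equation}\label{e:model}
\tilde U(T^+)w_g=o(1),\qquad\tilde U(t)w_g=w_{g(\cdot-t)}+o(1)\quad\text{if $t\ge0$ and }\supp g(\cdot-t)\subset[0,T].
\end{equation}

Take $g=T^{-1/2}\one_{[0,T]}\cos(\pi t/2T)$. For $t\in[0,T^+]$, write $g=g_1+g_2+g_3$ by cutting at the points $T-t$ and $T^+-t$. The second formula in \eqref{e:model} applies to $g_1$. Next, $\|w_{g_2}\|\le\sqrt\eps+o(1)$. Finally,
\[
\tilde U(t)w_{g_3}=\tilde U(T^+)w_{g_3(\cdot+T^+-t)}+o(1)=o(1).
\]
Thus $\tilde U(t)w_g$ lies within $\sqrt\eps+o(1)$ of $w_{\one_{[0,T]}g(\cdot-t)}$.

Integrating in $t$, we see that $W=\int_0^{T^+}\tilde U(t)w_g\,dt$ lies within $(\sqrt\eps+o(1))T^+$ of $w_{\mathsf g}$, where $\mathsf g(t)=\one_{[0,T]}(t)\int_0^tg$. We have $\|g\|_{L^2}=1/\sqrt2$ and $\|\mathsf g\|_{L^2}=\frac{2T}\pi\|g\|_{L^2}$. On the other hand,
\[
i(Q-\lambda)W=w_g-\tilde U(T^+)w_g=w_g+o(1).
\]
For small $\eps$, this gives $\limsup T\dd(\lambda)\le(2/\pi-C\sqrt\eps)^{-1}$. Letting $\eps\to0$ completes the proof.\qed

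\section{Waves that outlive the Ehrenfest time}\label{s:counter}

We prove Theorem~\ref{t:counter}. Let $\Sigma$ be a connected component of the hypersurface.

\medskip\noindent\textbf{Step 1: a degenerate homoclinic geodesic.}
We use the hyperboloid model, with Minkowski product $\langle\cdot,\cdot\rangle$. Take two distinct lifts $n_1^\perp$ and $n_2^\perp$ of $\Sigma$, where $n_1,n_2$ are spacelike unit vectors. For a unit tangent vector $(x,v)$, put
\[
Y_+=\langle x+v,n_1\rangle,\qquad Y_-=\langle x-v,n_2\rangle .
\]
Then $H_pY_\pm=\pm Y_\pm$. A common zero of $Y_+$ and $Y_-$ defines a geodesic asymptotic to $n_1^\perp$ in the future and to $n_2^\perp$ in the past.

At such a zero, let $e_j$ be the projection of $n_j$ onto $\{x,v\}^\perp$. On the Cauchy data $(J,J')$ of normal Jacobi fields, we have $dY_+=\langle J+J',e_1\rangle$ and $dY_-=\langle J-J',e_2\rangle$. So $\{Y_+,Y_-\}=0$ if $e_1\perp e_2$.

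This situation does occur. Take any $(x,v)$ and orthonormal vectors $e_1,e_2\in\{x,v\}^\perp$, which is possible since $n\ge3$. The unit vectors $e_1+(x+v)$ and $e_2+\beta(x-v)$ have product $-2\beta$, which equals $\langle n_1,n_2\rangle$ for a suitable $\beta$. By Witt's theorem, an isometry of hyperbolic space maps them to $\pm(n_1,n_2)$. We thus obtain a point $\rho_*$ where $Y_+=Y_-=\{Y_+,Y_-\}=0$, and where $dY_+$ and $dY_-$ are independent.

The projection of this geodesic to $M$ leaves a thin tubular neighborhood of $\Sigma$ only during a bounded time. Let $b\not\equiv0$ be smooth and supported in a ball that is disjoint from this tube and from the geodesic. Then $S\ne\emptyset$ and $\Ups(S)=1$.

\medskip\noindent\textbf{Step 2: an escape function.}
In the tube, let $f$ be the hyperbolic sine of the signed distance to $\Sigma$, and put $y_\pm=f\pm H_pf$. Then $H_py_\pm=\pm y_\pm$ and $f=(y_++y_-)/2$.

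Let $\psi\ge0$ be smooth, vanish exactly on a small interval $[-\eps_0,\eps_0]$, and satisfy $y\psi'(y)\ge0$. Let $G$ be smooth, concave and nondecreasing, equal to the identity near $0$, and constant beyond a very small value. The function $q=G(y_+^2+\psi(y_-))$ extends by a positive constant outside the tube. Since $tG'(t)\le G(t)$, it satisfies
\[
q\ge0,\qquad H_pq\le2q,\qquad b^2\le Cq .
\]
For a large fixed $t_1$, we have $q\circ\varphi^{t_1}=e^{2t_1}Y_+^2$ near $\rho_*$.

\medskip\noindent\textbf{Step 3: a squeezed state.}
In this step, $\Op$ denotes the Weyl quantization on half-densities. For symbols independent of $h$, it is intrinsic modulo $O(h^2)$. The subprincipal symbol of $\Lambda$ vanishes, so the commutator formula and Egorov's theorem at fixed times hold with errors $O(h^2)$.

In a chart, choose affine symplectic coordinates $(X,\Xi)$ centered at $\rho_*$, in which $dY_+=dX_1$ and $dY_-=dX_2$ at the origin. Let $u(0)$ be the image of $h^{-n/3}f_0(X/h^{2/3})$, with $f_0$ a Gaussian, by the associated metaplectic operator, cut off in the chart and normalized. Its Wigner function lives at the scales $|X|\sim h^{2/3}$ and $|\Xi|\sim h^{1/3}$. Hence $\|(\Lambda-\lambda)u(0)\|=O(\lambda^{2/3})$.

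Put $u(t)=e^{-it\Lambda}u(0)$ and $I(t)=\langle\Op(\chi_0q)u(t),u(t)\rangle$. Since $Y_+^2=O(|X|^2+|\Xi|^4)$, Egorov's theorem gives $I(t_1)=O(h^{4/3})$. The Fefferman--Phong inequality for $\chi_0(2q-H_pq)\ge0$ gives $I'\le2I+Ch^2$. By the sharp G{\aa}rding inequality,
\[
\|bu(t)\|^2\le CI(t)+Ch\le Ce^{2t}h^{4/3}+Ch,\qquad t\ge t_1 .
\]
For $0\le t\le t_1$, we have $bu(t)=O(h^\infty)$, because $\supp b$ avoids the geodesic. Negative times are treated in the same way, with $Y_-$ in place of $Y_+$.

Thus $\|bu(t)\|=O(h^\eps)$ for $|t|\le T/2$, where $T=(\frac43-2\eps)\log\lambda$ and $\eps>0$ is small. By \eqref{e:duhamel}, Lemma~\ref{l:wei} applies with $w=u(-T/2)$ and $L=C\lambda^{2/3}$. It gives $R_L(\lambda)\ge(2/\pi-o(1))T$, which proves the theorem.\qed

\appendix

\section{Pseudodifferential calculus}\label{s:calculus}

For $0\le\delta\le\frac12$, let $S_\delta$ be the class of $h$-dependent smooth functions $a$, supported in $\{\frac12\le p\le2\}$, such that $|\partial^\alpha a|\le C_\alpha h^{-\delta|\alpha|}$. Fix a partition of unity $(\psi_j)$ subordinate to a finite atlas. We set $\Op(a)=\sum_j\Op_j(\psi_ja)$, where $\Op_j$ is the semiclassical Weyl quantization in the $j$-th chart, cut off on both sides by a function equal to $1$ near $\supp\psi_j$.

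We use the following standard facts \cite[Chapters 4, 11 and 14]{Zw}.
\begin{itemize}
\item By the Calder\'on--Vaillancourt theorem, $\Op(a)$ is uniformly bounded on $L^2$ for $a\in S_{1/2}$. This remains true for symbols with values in a Hilbert space.
\item For $\chi\in C_c^\infty(\R_+^*)$, the operator $\chi(h\Lambda)$ is pseudodifferential with principal symbol $\chi(p)$.
\item If $\delta<\frac12$, operators whose symbols in $S_\delta$ have disjoint supports have product $O(h^\infty)$. By Egorov's theorem, for bounded $t$ and $a,c\in S_\delta$,
\begin{equation}\label{e:egorov}
c=1\text{ near }\varphi^t(\supp a)\quad\Longrightarrow\quad(1-\Op(c))\,e^{-it\Lambda}\Op(a)=O(h^\infty).
\end{equation}
\end{itemize}
All these estimates are uniform on bounded sets of symbols. In the critical class $S_{1/2}$ we need the following facts, which are close to those in \cite[Section 3]{SZ}.

\begin{lemma}\label{l:calculus}
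Let $a\in S_{1/2}$ and $\delta<\frac12$. Let $c$ be a symbol in $S_\delta$, or a function on $M$ satisfying the same estimates. In operator norm,
\begin{gather*}
\Op(c)\Op(a)=\Op(ca)+O(h^{1/2-\delta}),\qquad\Op(a)\Op(c)=\Op(ca)+O(h^{1/2-\delta}),\\
\Op(a)^*=\Op(\bar a)+O(h^{1/2}),\qquad i[\Lambda,\Op(a)]=\Op(H_pa)+O(h^{1/2}).
\end{gather*}
\end{lemma}

\begin{proof}
We first show that a change of coordinates $\Theta$ modifies the Weyl quantization of $a$ by $O(h^{1/2})$. With $z=(x+y)/2$, we have near the diagonal
\[
\Theta(x)-\Theta(y)=\big(d\Theta(z)+O(|x-y|^2)\big)(x-y),\qquad\tfrac12(\Theta(x)+\Theta(y))=\Theta(z)+O(|x-y|^2).
\]
Make the usual linear change of the frequency variable in the kernel. The resulting amplitude differs from the transformed symbol at $(z,\xi)$ by
\[
\sum_{|\alpha|\in\{1,2\}}(x-y)^\alpha c_\alpha,
\]
where $h^{(|\alpha|-1)/2}c_\alpha$ satisfies the estimates of $S_{1/2}$. Integration by parts in $\xi$ replaces each term by $(ih\partial_\xi)^\alpha c_\alpha$, which is $h^{1/2}$ times such an amplitude. The claim follows from the Calder\'on--Vaillancourt theorem.

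The first three formulas now follow from the Weyl calculus in one chart. For the last one, note that near $\supp a$ the Weyl symbol of $h\Lambda$ in a chart is $p+hp_1$, where $p_1$ has bounded derivatives. The terms of even order cancel in a commutator. The remaining errors involve $h^2\partial^3a$ and $h\,\partial a$, so
\[
i[\Lambda,\Op_j(\psi_ja)]=\Op_j(\psi_jH_pa)+\Op_j(aH_p\psi_j)+O(h^{1/2}).
\]
Since $\sum_jH_p\psi_j=0$, the second terms add up to $O(h^{1/2})$, by the first part of the proof.
\end{proof}

A \emph{blow-up} of finitely many symbols $a_i\in S_{1/2}$ consists of a sequence $h\to0$ and of points $\rho_h\to\rho_\infty$ such that, in canonical local coordinates,
\[
a_i(\rho_h+\sqrt h\,Z)\to a_{i,\infty}(Z)\quad\text{in }C^\infty_{\rm loc}.
\]
The limits are functions on the symplectic vector space $T_{\rho_\infty}T^*M$. We quantize them by the Weyl rule with Planck constant $1$. The next lemma is an instance of the method of limit operators; see for example \cite{LS}.

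\begin{lemma}\label{l:blowup}
Let $B$ be a finite linear combination of products of the operators $\Op(a_i)$. For each blow-up, let $B_\infty$ be the same expression in the operators $a_{i,\infty}^w$. Then $\limsup_{h\to0}\|B\|\le\sup\|B_\infty\|$, where the supremum is over all blow-ups.
\end{lemma}

\begin{proof}
By Lemma~\ref{l:calculus} and its proof, a quadratic partition of unity on $M$ reduces the problem to one chart. After rescaling by $\sqrt h$, we then have $B=c_h^w$, where the symbols $c_h$ are bounded together with all their derivatives on $\R^{2n}$. The Moyal product is continuous for bounded $C^\infty_{\rm loc}$ convergence. So it suffices to bound $\limsup\|c_h^w\|$ by the supremum of $\|c_\infty^w\|$ over the local limits $c_\infty$ of translates of $c_h$.

Conjugation by the Bargmann isometry turns $c_h^w$ into an operator $K_h$ on $L^2(\R^{2n})$. It has the same norm, and its kernel is uniformly $O(\langle Z-Z'\rangle^{-\infty})$. Let $\chi\in C_c^\infty(B(0,1))$ be real with $\|\chi\|_{L^2}=1$, and put $\chi_Y=D^{-n}\chi((\cdot-Y)/D)$ for $D\ge1$. Then $\int\chi_Y^2\,dY=1$, and the Schur test gives
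\[
\int\|[\chi_Y,K_h]f\|^2\,dY\le CD^{-2}\|f\|^2 .
\]
Consequently,
\[
\|K_h\|\le\sup_Y\|K_h\one_{B(Y,D)}\|+C/D .
\]
Choose almost maximizing points $Y_h$, translate them to the origin, and extract a subsequence along which the symbols converge to some $c_\infty$. By dominated convergence, the translated operators $K_h\one_{B(0,D)}$ converge in Hilbert--Schmidt norm. Their limit has norm at most $\|c_\infty^w\|$. Finally, let $D\to\infty$.
\end{proof}

\section{The fractal uncertainty principle for unbounded sets}

A set $X\subset\R^d$ is \emph{$\nu$-porous on lines from scales $r_0$ to $r_1$} if every segment of length $r\in(r_0,r_1)$ contains a point $x$ such that $B(x,\nu r)\cap X=\emptyset$. We use the following result of Cohen \cite[Theorem 1.1]{Co}, due for $d=1$ to Bourgain and Dyatlov \cite{BD18}. Here $\hat f(\xi)=\int e^{-2\pi ix\cdot\xi}f(x)\,dx$.

\begin{quote}
Let $X\subset[-1,1]^d$ be $\nu$-porous on lines from scales $\hbar$ to $1$, and let $Y\subset[-\hbar^{-1},\hbar^{-1}]^d$ be $\nu$-porous on lines from scales $1$ to $\hbar^{-1}$. If $\supp\hat f\subset Y$, then $\|\one_Xf\|\le C\hbar^\beta\|f\|$, where $C,\beta>0$ depend only on $\nu$ and $d$.
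\end{quote}

The boundedness assumptions are removed by almost orthogonality, as in \cite[Proposition 2.9]{DJN}.

\begin{lemma}\label{l:cohen}
Let $X,Y\subset\R^d$ be $\nu$-porous on lines from scales $1/A$ to $A$, with $A$ large. Then $\|\one_X(x)\one_Y(D)\|\le CA^{-\beta}$, where $C,\beta>0$ depend only on $\nu$ and $d$.
\end{lemma}

\begin{proof}
The $\nu/(2A)$-neighborhoods of $X$ and $Y$ are $\nu/2$-porous on lines at the same scales. Choose smooth functions $f$ and $g$ supported in these neighborhoods, equal to $1$ on $X$ and $Y$ respectively, whose derivatives of order $k$ are $O(A^k)$. With a partition of unity, write $f=\sum f_j$ and $g=\sum g_k$, where the pieces are supported in the cubes of side $2A$ centered at $Aj$ and $Ak$, for $j,k\in\mathbb Z^d$. Put $T_{jk}=f_j(x)g_k(D)$.

After translation and dilation, the quoted theorem applies with $\hbar=A^{-2}$ and a smaller value of $\nu$. It gives $\|T_{jk}\|\le CA^{-2\beta}$. If $\sigma=|j-j'|+|k-k'|$ exceeds a constant, the support properties and integration by parts give, for every $l$,
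\[
\|T_{jk}T_{j'k'}^*\|+\|T_{jk}^*T_{j'k'}\|\le C_lA^{2d}\sigma^{-l}.
\]
Taking $l$ large, the Cotlar--Stein lemma yields $\|f(x)g(D)\|\le CA^{-\beta}$.
\end{proof}

\end{document}
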